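# Presentations of monomial ideals and the resolution property of toric threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A scheme has the resolution property if each of its coherent sheaves is a quotient of a vector bundle. We prove that every toric variety of dimension three has this property, over any field and with no assumption on the fan. For that we present divisorial ideals locally by two generators, and glue the presentations with the help of two disjoint curves. The method also applies to complete normal threefolds with finitely generated Cox ring, and to all normal threefolds with isolated singularities over a finite field.

## 1. Introduction

Let $X$ be a separated scheme of finite type over a field. A **vector bundle** on $X$ is a locally free coherent sheaf, and $X$ has the **resolution property** if each coherent sheaf on $X$ is a quotient of a vector bundle. On quasi-projective varieties and on $\mathbb Q$-factorial varieties, sums of line bundles suffice [SGA6, Exp. II]. A complete toric threefold, however, may have no nontrivial line bundle at all. Totaro [To] asked whether separated schemes have the resolution property, and pointed out that this was unknown already for Fulton's toric threefold with trivial Picard group. The case of toric threefolds was taken up in [Pa, GK, PS] and is recorded as open in [Gr2].

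We settle this case: *every toric variety of dimension three, over any field, has the resolution property* (6.3). Over an algebraically closed field, the tensor powers of finitely many bundles of rank three suffice. The same holds for complete normal threefolds with finitely generated Cox ring (6.2). We also prove that *every normal threefold with isolated singularities over a finite field has the resolution property* (7.3).

To our knowledge the best earlier results are the following. Schröer and Vezzosi [SV] proved the resolution property for normal surfaces, and Gross [Gr1] for all separated surfaces. Payne [Pa] found complete toric threefolds with no nontrivial equivariant bundle of rank at most three. Perling and Schröer [PS] showed that every complete toric threefold over an infinite field nevertheless carries nontrivial vector bundles. Mathur and Schröer [MS] proved that a variety has the resolution property outside a closed subset of codimension three. For a threefold this leaves out finitely many points, and these points are our concern.

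Part of our argument resembles a construction of Chachólski, Scolamiero and Vaccarino [CSV]. To describe multidimensional persistent homology by free modules, they pass to monomial ideals, present each ideal with one relation for every pair of generators, and splice these presentations together using chosen lifts. We also work with presentations of ideals. On a toric variety the relations of a pair need not form a free module, and the generators exist only locally. In Section 3 we show that in dimension three a single pair of generators is enough. Its module of relations does not depend on the pair, and so is defined globally.

The obstruction to gluing the local presentations lies in a second cohomology group, as it does in [SV, Gr1]. There it is removed by twisting with a suitable bundle. In Section 4 we cancel it instead against a class supported on a curve, by a variant of Serre's construction (see [Ha2]). The required curves are found in Section 5, and Section 6 draws the conclusions. Section 7 treats finite fields, where we combine our gluing with a theorem of [MS].

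## 2. Notation

**2.1.** Unless stated otherwise, the ground field $k$ is algebraically closed. A **variety** is an integral separated scheme of finite type over $k$, and a **threefold** is a variety of dimension three. Toric varieties are normal. The regular locus of $X$ is denoted by $X_{\rm reg}$ and its canonical bundle by $\omega$. For a closed point $s$ we put $X_s:=\operatorname{Spec}\mathcal O_{X,s}$ and $X_s^\circ:=X_s\setminus\{s\}$.

An open subset $j\colon V\hookrightarrow X$ of a normal variety is **big** if its complement has codimension at least two. In that case $j_*$ sends vector bundles to reflexive coherent sheaves, and $F=j_*(F|_V)$ for any reflexive $F$. Two normal varieties are **isomorphic in codimension one** if they have isomorphic big open subsets.

**2.2.** The resolution property passes to open subschemes, since coherent sheaves extend. It also descends from the algebraic closure of an arbitrary field $k$. Indeed, a surjection from a vector bundle onto $F_{\bar k}$ is defined over a finite extension $k'$. Pushing it forward along the finite flat map $X_{k'}\to X$ gives a surjection from a vector bundle onto $F\otimes_k k'$, and hence onto $F$.

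**2.3.** Let $T\subset X$ be closed with complement $U$. For a coherent sheaf $G$ there is an exact sequence:
$$H^1(U,G)\xrightarrow{\ \partial\ }H^2_T(X,G)\xrightarrow{\ \iota\ }H^2(X,G).$$
The middle term is additive for disjoint unions of closed sets. On an affine scheme $\partial$ is an isomorphism. In particular $H^2_{\{s\}}(X,G)=H^1(X_s^\circ,G)$ for a closed point $s$.

Let $P$ and $K$ be coherent sheaves which are locally free on $U$. Extensions $0\to K\to E\to P\to0$ on $U$ are classified by elements $\theta$ of $H^1(U,\mathcal Hom(P,K))$. We call $\partial\theta$ the **boundary value** of the extension. For any closed point $t$, it determines the restriction of the extension to $X_t\setminus T$, because $X_t$ is affine.

**2.4.** A **curve** in a threefold $X$ is a complete reduced subscheme $C$ of pure dimension one. Assume $C\subset X_{\rm reg}$. Since $C$ is Cohen–Macaulay, $\mathcal O_C$ has local free resolutions of length two, and $\mathcal Ext^i(\mathcal O_C,\mathcal O_X)=0$ for $i\neq2$. Put:
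$$\Lambda_C:=\mathcal Ext^2(\mathcal O_C,\mathcal O_X)=\omega_C\otimes\omega^{-1}.$$
For a smooth curve this is the determinant of the normal bundle.

If $G$ is coherent and locally free near $C$, then $H^0(G\otimes\Lambda_C)=\operatorname{Ext}^2(\mathcal O_C,G)$. The surjection $\mathcal O_X\to\mathcal O_C$ therefore induces maps:
$$\kappa\colon H^0(G\otimes\Lambda_C)\to H^2_C(X,G),\qquad \gamma:=\iota\kappa\colon H^0(G\otimes\Lambda_C)\to H^2(X,G).$$
We call $\gamma$ the **Gysin map**. It is compatible with direct sums of sheaves and with disjoint unions of curves.

## 3. Presentations of divisorial ideals

Let $X$ be a normal variety. The complement of a nonempty affine open subset is a reduced Weil divisor $Z$, with ideal sheaf $\mathcal O(-Z)$. For an invariant affine open subset of a toric variety, this is a monomial ideal on every invariant chart. It is well known that these are the only sheaves one needs to resolve:

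**3.1. Proposition.** *Assume that each closed point $x$ has an affine open neighbourhood $U=X\setminus Z$ and a morphism $E\to\mathcal O(-Z)$ from a vector bundle which is surjective at $x$. Then there are finitely many of these bundles such that every coherent sheaf is a quotient of a finite direct sum of their tensor powers.*

*Proof.* Put $I=\mathcal O(-Z)$, and let $U'\subset U$ be a neighbourhood of $x$ on which $E\to I$ is surjective. Let $F$ be coherent, and choose finitely many generators of $F(U)$. For large $m$, each of them extends to a morphism $I^m\to F$, by Deligne's formula $F(U)=\operatorname{colim}_m\operatorname{Hom}(I^m,F)$ [Ha1, Appendix]. The sum of the compositions $E^{\otimes m}\to I^m\to F$ is surjective on $U'$. Finitely many of the sets $U'$ cover $X$, and they do not depend on $F$. ∎

In [CSV] two generators $x^v$ and $x^w$ of a monomial ideal contribute the module of relations $\langle x^v\rangle\cap\langle x^w\rangle=\langle x^{\max\{v,w\}}\rangle$. Here is the form this takes over any domain $R$. For a nonzero ideal $J$, let $J^{-1}$ be the module of fractions $\lambda$ with $\lambda J\subset R$.

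**3.2. Lemma.** *Let $J=(f,g)$ with $f$ and $g$ nonzero. Then $(f)\cap(g)=fgJ^{-1}$, and the following sequence is exact:*
$$0\to J^{-1}\xrightarrow{\ \lambda\mapsto(\lambda g,-\lambda f)\ }R^2\xrightarrow{\ (f,g)\ }J\to0.$$

*Proof.* Over the field of fractions, the solutions of $af+bg=0$ are the pairs $(\lambda g,-\lambda f)$. Such a pair lies in $R^2$ exactly when $\lambda\in J^{-1}$, which is also the condition for $\lambda fg$ to lie in $(f)\cap(g)$. ∎

Thus if $\mathcal O(-Z)$ is generated by a pair, the relations form the sheaf $\mathcal O(Z)$, whichever pair is chosen. We next show that a pair can be found on punctured spectra. The argument combines Burch's bound on analytic spread [Bu] with the reductions of Northcott and Rees [NR].

**3.3. Proposition.** *Let $Z$ be an effective Weil divisor on a normal threefold $X$ such that the $\mathcal O_X$-algebra $\bigoplus_{m\ge0}\mathcal O(-mZ)$ is finitely generated. Then there are $d\geq1$ and a finite set $S\subset Z$ of closed points such that $dZ$ is Cartier outside $S$ and, for each $s$ in $S$, there is an exact sequence on $X_s^\circ$:*
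$$0\to\mathcal O(dZ)\to\mathcal O^2\to\mathcal O(-dZ)\to0.$$

*Proof.* By finite generation there is $d$ for which $I:=\mathcal O(-dZ)$ satisfies $I^m=\mathcal O(-mdZ)$ for all $m$. Let $(R,\mathfrak m)$ be the local ring of $X$ at a point of $Z$ of codimension $h\in\{2,3\}$ in $X$. We write $I$ also for the stalk at this point.

By prime avoidance, choose $y$ in $\mathfrak m$ which vanishes on no component of $Z$ through the point. Membership in $I^m$ is a condition on orders of vanishing along these components, so $y$ is a nonzerodivisor on each $R/I^m$. It is then a nonzerodivisor on the ring $\bigoplus I^m/I^{m+1}$, which has dimension $h$. Hence $\bigoplus I^m/\mathfrak mI^m$ has dimension at most $h-1$. The residue field is infinite, so graded Noether normalization and Nakayama's lemma give an ideal $J\subset I$, generated by $h-1$ elements, with $JI^m=I^{m+1}$ for large $m$.

If $J=(f)$ is principal, the elements of $f^{-1}I$ preserve $I^m$ and so are integral over $R$. By normality $I=(f)$. This applies when $h=2$. As $X$ is regular in codimension one, $I$ is invertible outside a finite set $S\subset Z$. We take $S$ minimal.

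For $s$ in $S$ we then have $J=(f,g)$ with both elements nonzero. On $X_s^\circ$ we can cancel the invertible ideal $I^m$ to get $J=I$. The sequence in 3.2 restricts to the required one. ∎

**3.4. Example.** Let $R=k[x,y,z,w]/(xy-zw)$, and let $Z$ be the plane with monomial ideal $J=(x,z)$. The relations between $x$ and $z$ are generated by $(z,-x)$ and $(y,-w)$. They correspond to the generators $1$ and $y/z$ of $J^{-1}=\mathcal O(Z)$. This module is not free, so the presentation exhibits $R^2$ as an extension of two non-free modules. Our vector bundles look like this at the points of $S$, up to a free summand.

## 4. Local vs. global presentations

In this section $X$ is a complete normal threefold. Local presentations are going to be glued to an extension that is defined only outside a curve. The following form of Serre's criterion tells us when its middle term extends across that curve.

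**4.1. Lemma.** *Let $c$ be a closed point of a curve $C\subset X_{\rm reg}$. Let $P$ and $K$ be free of finite rank on $X_c$, and let $b\colon P\to K\otimes\Lambda_C$ be surjective. Then the extension of $P$ by $K$ on $X_c\setminus C$ with boundary value $\kappa(b)$ has a free middle term.*

*Proof.* Choose a free resolution $0\to L_2\to L_1\to\mathcal O\to\mathcal O_C\to0$ on $X_c$. Applying $\mathcal Hom(-,K)$ gives an exact sequence:
$$0\to K\to K\otimes L_1^\vee\xrightarrow{\ \delta\ }K\otimes L_2^\vee\to K\otimes\Lambda_C\to0.$$
Lift $b$ to $b'\colon P\to K\otimes L_2^\vee$. On $X_c\setminus C$ the first three terms form a short exact sequence, which we pull back along $b'$.

These three terms represent $R\mathcal Hom(\mathcal O_C,K)$, their projection to $K$ is the morphism that induces $\kappa$, and $b'$ is a cocycle representing $b$. The boundary value of the pull-back is therefore $\pm\kappa(b)$. The sign does not affect the middle term, which is the restriction of the kernel of:
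$$(\delta,-b')\colon (K\otimes L_1^\vee)\oplus P\to K\otimes L_2^\vee.$$
Since $b$ is surjective, this is a surjection of free modules on all of $X_c$. Its kernel is free. ∎

Let $S$ be a finite set of closed points and $G$ a coherent sheaf which is locally free outside $S$. We say that a curve $C\subset X_{\rm reg}\setminus S$ is **adapted** to $G$ if:

- the sheaf $G\otimes\Lambda_C$ is generated by global sections;
- the Gysin map $\gamma\colon H^0(G\otimes\Lambda_C)\to H^2(X,G)$ is surjective.

Such a curve is also adapted to any direct summand of $G$. We say that $X$ has **enough curves** if, for all $S$ and $G$ as above, there are two disjoint adapted curves in $X_{\rm reg}\setminus S$.

**4.2. Proposition.** *Assume $X$ has enough curves. Let $F$ and $K$ be reflexive sheaves which are locally free outside a finite set $S$ of closed points. Assume that for each $s$ in $S$ there is an exact sequence $0\to K\to\mathcal O^r\to F\to0$ on $X_s^\circ$. Then for any closed point $x\notin S$ there is a vector bundle $E$ on $X$ with a morphism $E\to F$ which is surjective at $x$.*

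*If $F$ and $K$ have rank one and the adapted curves can be chosen smooth, then $E$ can be chosen of rank three.*

*Proof.* Choose disjoint curves $C_1$ and $C_2$ which avoid $S\cup\{x\}$ and are adapted to $\mathcal Hom(F,K)\oplus K$. Put $C=C_1\cup C_2$ and $U=X\setminus(S\cup C)$.

(1) Let $G$ be either $\mathcal Hom(F,K)$ or $K$. Consider the Gysin map of $C$:
$$\gamma\colon H^0(G\otimes\Lambda_{C_1})\oplus H^0(G\otimes\Lambda_{C_2})\to H^2(X,G).$$
It is surjective on each summand, so its kernel projects onto each summand. Consequently *the kernel of $\gamma$ generates the sheaf $G\otimes\Lambda_C$*. This is the reason for using two curves.

(2) By 2.3 the given local sequences define an element $\alpha$ of $H^2_S(X,\mathcal Hom(F,K))$. Since the Gysin map is surjective, there is $a\colon F\to K\otimes\Lambda_C$ with $\gamma(a)=-\iota(\alpha)$. By (1) there are sections $b_1,\dots,b_N$ which generate $K\otimes\Lambda_C$ and satisfy $\gamma(b_i)=0$. Put $P:=F\oplus\mathcal O^N$. We get a surjection:
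$$b:=(a,b_1,\dots,b_N)\colon P\to K\otimes\Lambda_C.$$

(3) Consider the element:
$$\big((\alpha,0,\dots,0),\ \kappa(b)\big)\ \in\ H^2_S(X,\mathcal Hom(P,K))\oplus H^2_C(X,\mathcal Hom(P,K)).$$
By (2) its image in $H^2(X,\mathcal Hom(P,K))$ is zero. According to 2.3 it is the boundary value of an extension of vector bundles on $U$:
$$0\to K\to E_U\to P\to0.$$

(4) Let $j\colon U\to X$ be the inclusion and $E:=j_*E_U$. This is a coherent sheaf whose stalk at a closed point $t$ is $H^0(X_t\setminus(S\cup C),E_U)$. For $t$ in $S$, the restriction of $E_U$ to $X_t^\circ$ is $\mathcal O^r\oplus\mathcal O^N$. For $t$ in $C$, its restriction to $X_t\setminus C$ is free by 4.1. As $X$ is normal, the stalk is free in both cases. Thus $E$ is a vector bundle.

(5) Since $F$ is reflexive, the surjection $E_U\to P|_U\to F|_U$ extends to a morphism $E\to F$. It is surjective at $x$ because $x$ lies in $U$.

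Under the additional assumptions, $\mathcal Hom(F,K)\otimes\Lambda_C$ and $K\otimes\Lambda_C$ are line bundles on $C$. By (1), a general solution $a$ of $\gamma(a)=-\iota(\alpha)$ has finitely many zeros, and a general $b_1$ with $\gamma(b_1)=0$ vanishes at none of them. Then $(a,b_1)$ is already surjective, and we can take $N=1$. ∎

## 5. Curves in the regular locus

We first use duality to turn surjectivity of the Gysin map into a statement about extending sections.

**5.1. Proposition.** *Let $X$ be a complete normal threefold, $V\subset X_{\rm reg}$ a big open subset of $X$, and $G$ a coherent sheaf which is locally free on $V$. Put $B:=G^\vee\otimes\omega$ on $V$. There is an exact sequence*
$$0\to B\to B'\to\mathcal O_V^{e}\to0$$
*with the following property. If $C\subset V$ is an irreducible curve and $H^0(V,B')\to H^0(C,B'|_C)$ is surjective, then so is $\gamma\colon H^0(G\otimes\Lambda_C)\to H^2(X,G)$.*

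*Proof.* Let $\omega_X^\bullet$ be the dualizing complex and $\mathbb D:=R\mathcal Hom(-,\omega_X^\bullet)$. Grothendieck duality [Ha1] gives $H^2(X,M)^\vee=H^{-2}(X,\mathbb DM)$ for a bounded above complex $M$ with coherent cohomology. On $V$ we have $\mathbb DG=B[3]$. Restriction to $V$ is thus a map from a finite dimensional space:
$$\Xi:=H^2(X,G)^\vee=H^{-2}(X,\mathbb DG)\longrightarrow H^1(V,B).$$

This map is injective. To see it, let $I$ be the ideal of $T=X\setminus V$. The kernel is a quotient of:
$$H^{-2}_T(X,\mathbb DG)=\operatorname{colim}_n\operatorname{Ext}^{-2}(\mathcal O/I^n,\mathbb DG)=\operatorname{colim}_n H^2(X,\mathcal O/I^n\otimes^{L}G)^\vee.$$
The last groups vanish, since the cohomology sheaves of $\mathcal O/I^n\otimes^LG$ lie in degrees at most zero and have support of dimension at most one.

The Gysin map is obtained by applying $H^2$ to $R\mathcal Hom(\mathcal O_C,G)\to G$. As $\mathcal O_C$ is a perfect complex, $\mathbb D$ turns this morphism into the natural one:
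$$\mathbb DG\to\mathcal O_C\otimes^L\mathbb DG=B|_C[3].$$
Hence the transpose of $\gamma$ is the composition $\Xi\hookrightarrow H^1(V,B)\to H^1(C,B|_C)$.

Note that $H^0(V,\mathcal O)=k$. Let $0\to B\to B'\to\Xi\otimes\mathcal O_V\to0$ be the extension whose connecting homomorphism is the inclusion $\Xi\hookrightarrow H^1(V,B)$. Suppose $\eta\in\Xi$ restricts to zero on $C$. Then the constant section $\eta$ lifts to $B'|_C$. By assumption this lift extends to a section of $B'$ on $V$. Its image in $\Xi\otimes\mathcal O_V$ is constant, and so equals $\eta$. Therefore $\eta$ is zero in $H^1(V,B)$. This shows that the transpose of $\gamma$ is injective. ∎

The next lemma is a standard consequence of the Enriques–Severi–Zariski theorem. That theorem says that if a coherent sheaf $M$ on a projective scheme has depth at least two at all closed points, then $H^1(M(-n))=0$ for large $n$ [SGA2, Exp. XII].

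**5.2. Lemma.** *Let $Y$ be a normal projective variety of dimension two or three, $H$ a very ample divisor, and $B'$ a vector bundle on a big open subset $V$. For all large $n$, a general $D$ in $|nH|$ is a normal variety, $D\cap V$ is big in $D$, and $H^0(V,B')\to H^0(D\cap V,B')$ is surjective.*

When $Y$ is a surface, $D$ is thus a smooth curve contained in $V$.

*Proof.* The first two claims follow from Bertini's theorems. Let $M$ be the reflexive extension of $B'$ to $Y$. For large $n$ we have $H^1(Y,M(-nH))=0$, so $H^0(Y,M)\to H^0(D,M|_D)$ is surjective. The sheaf $M$ is Cohen–Macaulay outside a finite set, which a general $D$ avoids. Then $M|_D$ is Cohen–Macaulay with support $D$, and hence $H^0(D,M|_D)=H^0(D\cap V,B')$. ∎

**5.3. Proposition.** *A complete normal threefold which is isomorphic in codimension one to a normal projective variety has enough curves. The curves can be chosen smooth.*

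*Proof.* Let $S$ and $G$ be given, and let $Y$ be the projective variety, with very ample divisor $H$. Choose $V\subset X_{\rm reg}\setminus S$ which is a big open subset of both $X$ and $Y$. Let $B'$ be as in 5.1.

Apply 5.2 first to $Y$, with some large $n$, and then to the resulting surface, with some large $n'$. We obtain a smooth irreducible curve $C_1\subset V$ for which $H^0(V,B')\to H^0(C_1,B')$ is surjective. Its Gysin map is surjective by 5.1. Moreover $\Lambda_{C_1}$ is the restriction of $\mathcal O((n+n')H)$. Since $G|_V$ extends to a coherent sheaf on $Y$ and $n$ is large, $G\otimes\Lambda_{C_1}$ is generated by global sections. Thus $C_1$ is adapted to $G$.

The set $V\setminus C_1$ is still big in $X$ and in $Y$. The same construction applied to it gives $C_2$. ∎

## 6. Toric threefolds

We can now put the pieces together.

**6.1. Proposition.** *Let $X$ be a complete normal threefold such that:*

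1. *$X$ is isomorphic in codimension one to a normal projective variety;*
2. *the $\mathcal O_X$-algebra $\bigoplus_{m\geq0}\mathcal O(mD)$ is finitely generated for every Weil divisor $D$.*

*Then $X$ has the resolution property. More precisely, there are finitely many vector bundles of rank three such that every coherent sheaf is a quotient of a finite direct sum of their tensor powers.*

*Proof.* Let $x$ be a closed point and $X\setminus Z$ an affine open neighbourhood. Choose $d$ and $S\subset Z$ as in 3.3. By 5.3 we can apply 4.2 to $F=\mathcal O(-dZ)$ and $K=\mathcal O(dZ)$. We get a bundle $E$ of rank three and a morphism $E\to\mathcal O(-dZ)\subset\mathcal O(-Z)$ which is surjective at $x$. Now use 3.1. ∎

In characteristic zero, condition (2) holds for all varieties with klt singularities [Ko, Theorem 92]. In any characteristic, both conditions follow from finite generation of the rings:
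$$R(D,D'):=\bigoplus_{m,n\geq0}H^0(X,\mathcal O(mD+nD')).$$

**6.2. Corollary.** *The conclusion of 6.1 holds for a complete normal threefold on which $R(D,D')$ is finitely generated for all Weil divisors $D$ and $D'$. In particular it holds if the class group and the Cox ring are finitely generated.*

*Proof.* Let $U=X\setminus Z$ be affine. The ring $\bigoplus_mH^0(U,\mathcal O(mD))$ is a quotient of $R(D,Z)$. This gives (2).

By Chow's lemma and normality, $X$ has a big quasi-projective open subset $V$. Let $D$ be a Weil divisor which is ample and Cartier on $V$. The ring $A=\bigoplus_mH^0(V,\mathcal O(mD))$ is a finitely generated normal domain with $A_0=k$. After replacing $D$ by a multiple, it is generated in degree one. By ampleness, $V$ is an open subset of the normal projective variety $Y=\operatorname{Proj}A$.

Suppose $Y\setminus V$ contains a prime divisor $\Theta$. For large $m$ the sheaf $\mathcal O_Y(\Theta)(m)$ is generated by global sections, so it has a section outside $H^0(Y,\mathcal O(m))=A_m$. This section is regular on $V$, which contradicts the definition of $A_m$. Thus $V$ is big in $Y$, and (1) holds.

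For the last claim, adjoin to the Cox ring two variables of degrees $-[D]$ and $-[D']$. Then $R(D,D')$ is the degree zero part. It is the ring of invariants of a diagonalizable group, and so is finitely generated. ∎

**6.3. Corollary.** *Every toric variety of dimension three, over any field, has the resolution property.*

*Proof.* By 2.2 we may assume that the field is algebraically closed. A toric variety is an open subset of a complete one [Su], so we may also assume that it is complete.

Up to linear equivalence, any two Weil divisors are invariant, say $D=\sum a_\rho D_\rho$ and $D'=\sum a'_\rho D_\rho$. Let $v_\rho$ be the primitive generator of the ray $\rho$. Then $R(D,D')$ is the algebra of the monoid:
$$\{(u,m,n)\in\mathbb Z^3\times\mathbb N^2\ |\ \langle u,v_\rho\rangle+ma_\rho+na'_\rho\geq0\text{ for all }\rho\}.$$
This monoid is finitely generated by Gordan's lemma, so 6.2 applies. ∎

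For a normal variety, the resolution property implies both statements below [To, Theorem 1.1 and Section 2]. We therefore get:

**6.4. Corollary.** *Let $X$ be a toric threefold.*

1. *$X$ is the quotient of a quasi-affine scheme by a free action of some $GL_n$.*
2. *The Grothendieck groups of vector bundles and of perfect complexes on $X$ coincide.*

Gharib and Karu [GK] found toric threefolds whose Grothendieck group of perfect complexes is large, and noted that they could draw no conclusion about vector bundles. By 6.4.(2), their computations do apply to vector bundles.

**6.5. Example.** Fulton's threefold [Fu] is obtained from the fan over the faces of the cube with vertices $(\pm1,\pm1,\pm1)$ by replacing $(1,1,1)$ with $(1,2,3)$. All its line bundles are trivial. Let $x$ be the fixed point of one of the six maximal cones. The construction runs as follows.

- The complement $Z$ of the chart of $x$ is the sum of the four divisors of the opposite face. It contains the other five fixed points, and $S$ is among them.
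- At each point of $S$, the monomial ideal $\mathcal O(-dZ)$ is presented on the punctured spectrum by a pair of generators.
- The obstruction to gluing these presentations lies in $H^2(X,\mathcal O(2dZ))$. It is cancelled on two disjoint complete intersection curves, taken in a projective toric variety with the same eight rays.
- The result is a bundle of rank three. Outside $S$ and the two curves, it is an extension of $\mathcal O(-dZ)\oplus\mathcal O$ by $\mathcal O(dZ)$.

The dual bundle has a section which vanishes on $Z$ and not at $x$. No line bundle has such a section.

## 7. Threefolds over finite fields

For isolated singularities over $k=\overline{\mathbb F}_p$, neither condition of 6.1 is needed. We use four known results.

- **(a)** A complete normal surface over $\overline{\mathbb F}_p$ is projective [Ar, Corollary 2.11].
- **(b)** If the normalization of a reduced separated scheme of finite type is projective, then every finite subset of the scheme lies in an affine open subset [Gr1, Theorem 3.3].
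- **(c)** A separated noetherian scheme has the resolution property if it has an affine open subset whose reduced complement is affine [MS, Sections 3–5].
- **(d)** A threefold has a resolution of singularities which is an isomorphism over its regular locus, and a projective threefold has a projective resolution [CP].

The combination of (a) and (b) for threefolds is already noted in [MS]. Our task is to produce enough curves. General complete intersections in a projective model may now hit the singular points of $X$, so we cut only once there, and then move to a different surface.

**7.1. Lemma.** *Let $X$ be a complete normal threefold, $S$ a finite set of closed points, and $B'$ a vector bundle on $V=X\setminus S$. There is a birational morphism $\pi\colon Y\to X$ from a smooth projective variety, with very ample divisor $H$, such that for large $n$ and general $D$ in $|nH|$ the following map is surjective:*
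$$H^0(V,B')\to H^0(D\cap\pi^{-1}V,\pi^*B').$$

*Proof.* Extend $B'$ to a coherent sheaf on $X$, and take the closure of $V$ in its Grassmannian of locally free quotients of the same rank. Then apply Chow's lemma and (d). We get $\pi\colon Y\to X$ such that $\pi^*B'$ extends to a vector bundle $M$ on $Y$. Choose $c$ so that $M$ is a subbundle of a sum of copies of $\mathcal O(cH)$.

Let $\Theta_1,\dots,\Theta_l$ be the prime divisors contained in $\pi^{-1}S$. A general $D$ is a smooth surface which maps birationally onto its image. The curves $\Gamma_i=D\cap\Theta_i$ are integral and distinct, and they make up $D\cap\pi^{-1}S$ apart from finitely many points. They are contracted by $\pi$, so their intersection matrix $n(H\cdot\Theta_i\cdot\Theta_j)$ is negative definite.

Let $\sigma$ be a section of $M$ on $D\cap\pi^{-1}V$. Let $\Delta=\sum m_i\Gamma_i$ be the smallest effective divisor for which $\sigma$ extends to a section of $M|_D(\Delta)$. If $m_i>0$, this section does not vanish identically on $\Gamma_i$, and so $(cH+\Delta)\cdot\Gamma_i\geq0$. Multiplying by $m_i$, summing, and dividing by $n$ gives:
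$$-\sum_{i,j}m_im_j\,(H\cdot\Theta_i\cdot\Theta_j)\ \leq\ c\sum_im_i\,(H^2\cdot\Theta_i).$$
The left side is a positive definite quadratic form and the right side is linear. Hence the $m_i$ are bounded by an integer $m$ independent of $n$, $D$ and $\sigma$.

Put $M':=M(m\sum\Theta_i)$. For large $n$ we have $H^1(Y,M'(-nH))=0$, so $\sigma$ lifts to $H^0(Y,M')$. The lift restricts to an element of $H^0(\pi^{-1}V,\pi^*B')$, which equals $H^0(V,B')$ by normality. ∎

**7.2. Proposition.** *A complete normal threefold over $\overline{\mathbb F}_p$ with isolated singularities has enough curves.*

*Proof.* Let $S$ and $G$ be given. Enlarge $S$ so that it contains the singular points, and put $V=X\setminus S$. Take $B\subset B'$ as in 5.1, and $\pi$ and $D$ as in 7.1. Let $X'\subset X$ be a dense open subset over which $\pi$ is an isomorphism.

Consider the Stein factorization $D\to D_0\xrightarrow{\nu}X$. The surface $D_0$ is normal and complete, so it is projective by (a). The set $\nu^{-1}V$ is big in $D_0$, and by 7.1 every section of $\nu^*B'$ on it comes from $V$. By 5.2, a general hypersurface section $C'\subset D_0$ of large degree is a smooth curve in $\nu^{-1}V$ for which
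$$H^0(V,B')\to H^0(C',\nu^*B')\quad\text{is surjective.}\tag{$*$}$$
We may assume that $C'$ lies in the regular locus of $D_0$ and meets $\nu^{-1}X'$. By adjunction we may also assume that $\nu^*B^\vee\otimes\omega_{C'}$ is generated by global sections.

Let $C=\nu(C')$. Then $C'$ is the normalization of $C$, and $H^0(C,B')$ is a subspace of $H^0(C',\nu^*B')$. By $(*)$ and 5.1, the Gysin map of $C$ is surjective. Furthermore, a section of $\nu^*B$ on $C'$ extends by $(*)$ to a section of $B'$ on $V$. The image of this section in $\mathcal O_V^e$ is constant, hence zero. Therefore:
$$H^0(C,B)=H^0(C',\nu^*B).\tag{$**$}$$

We check that $A:=G\otimes\Lambda_C=B^\vee\otimes\omega_C$ is generated by global sections. At a regular point of $C$ this follows from the inclusion $\nu_*\omega_{C'}\subset\omega_C$, which is an equality there.

Let $\mathfrak m$ be the ideal of a singular point of $C$. We need $H^1(\mathfrak mA)\to H^1(A)$ to be injective. Since $\mathcal Hom(\omega_C,\omega_C)=\mathcal O_C$, duality on $C$ identifies the transpose of this map with:
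$$H^0(C,B)\to H^0(C,B\otimes\mathfrak m^{-1}).$$
The ideal $\mathfrak m$ is not invertible, so $\mathfrak m\,\mathfrak m^{-1}=\mathfrak m$. It follows that $\mathfrak m^{-1}$ is integral over $\mathcal O_C$ and lies in $\nu_*\mathcal O_{C'}$. The transpose is then surjective by $(**)$. Thus $C_1:=C$ is adapted to $G$.

Now repeat the construction. As $C_1$ meets $X'$, the image of a new general $D$ does not contain $C_1$. The set $\nu^{-1}C_1$ in the new surface $D_0$ is then finite, and a general $C'$ avoids it. This gives $C_2$. ∎

**7.3. Corollary.** *Every normal threefold with isolated singularities over an algebraic extension of $\mathbb F_p$ has the resolution property.*

*Proof.* By 2.2 we may pass to $\overline{\mathbb F}_p$ and to a connected component $X$. Take a Nagata compactification, and use (d) to resolve its singularities away from the singular points of $X$. By 2.2 again, we may thus assume that $X$ is complete.

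Let $x$ be a closed point and $U=X\setminus Z$ an affine open neighbourhood. By (a) and (b) there is an affine open subset $W$ of $Z$ which contains the generic points of $Z$ and the singular points of $X$ on $Z$. Then $U\cup W$ is a big open subset of $X$ which contains $x$ and all the singular points. By (c) it carries a vector bundle that surjects onto $\mathcal O(-Z)$.

Let $F$ be the reflexive extension of this bundle to $X$. We get a morphism $F\to\mathcal O(-Z)$ which is surjective at $x$. The sheaf $F$ is locally free outside a finite set $S\subset X_{\rm reg}\setminus\{x\}$. At the points of $S$ it has depth two, and hence projective dimension one. After adding free summands we have presentations
$$0\to\mathcal O_s^n\to\mathcal O_s^r\to F_s\to0$$
with the same $n$ for all $s$ in $S$. By 7.2 we can apply 4.2 with $K=\mathcal O^n$. This gives a vector bundle $E$ and a composition $E\to F\to\mathcal O(-Z)$ which is surjective at $x$. The corollary follows from 3.1. ∎

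Dimension three is essential to our arguments: it makes two generators suffice in 3.3, and it lets a complete intersection of codimension two fit into a big open subset in 5.3. The curves are general, so the construction says nothing about equivariant bundles. We have also not settled the question for arbitrary normal threefolds. In characteristic zero, we do not know whether every complete threefold with only ordinary double points has enough curves.
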